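\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{defn}[lemma]{Definition}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\Poi}{\mathbf{Poi}}
\newcommand{\acc}{\mathrm{acc}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator*{\avg}{avg}

\title{Simulating Probability Queries with a Sublinear Number of Samples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study which quantities can be estimated from fewer samples than it takes to learn a distribution over $n$ elements. Our main result is a simulation theorem. Suppose that a Lipschitz function of the distribution, such as its distance to an arbitrary property, can be estimated from $m$ samples \emph{labeled with their probabilities} and $q$ adaptive probability queries. Then it can be estimated, with additional error $\epsilon$, from
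\[O\left(\frac{(q+1)\,n}{\epsilon^2\log(n/m)}\right)\]
ordinary samples. No symmetry or additivity is assumed, and the dependence on each of $m$, $q$ and $\epsilon$ is optimal. In particular, estimation is possible with $o(n)$ ordinary samples exactly when it is possible with $o(n)$ labeled samples.

We use the theorem to determine how much symmetry sublinear testing requires. For a transitive permutation group $G$, all $G$-invariant properties can be tested with $o(n)$ samples if and only if $|G|^{1/n}\to\infty$. At fixed accuracy $O(n^2/\log|G|)$ samples suffice, which for the symmetric group is the $n/\log n$ bound of Valiant and Valiant. We also estimate the distance to monotonicity over bounded-degree posets with the optimal $O(n/\log n)$ samples.

\textbf{Keywords:} Distribution Testing; Tolerant Testing; Dual Access; Permutation Groups; Monotonicity
\end{abstract}

\section{Introduction}

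Learning a distribution over $n$ elements to constant accuracy takes $\Theta(n)$ samples. A basic goal of distribution testing is to identify the questions that can be answered with fewer. For \emph{symmetric} properties, which ignore the names of the elements, there is a general answer: Valiant and Valiant \cite{VV17} showed that $O(n/\log n)$ samples suffice to estimate the distance to any such property.

Many properties of interest are not symmetric, and monotonicity over a poset is a leading example \cite{BFRV11}. Aliakbarpour, Gouleakis, Peebles, Rubinfeld and Yodpinyanee \cite{AGPRY19} showed that testing it over a matching takes $\Theta(n/\log n)$ samples. They extended the upper bound to bipartite posets of bounded degree by reducing to the symmetric setting. They also contrasted the problem with testing functions, where the algorithm sees the values of its input and far fewer probes often suffice.

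We show that algorithms of this second kind, when they are tolerant, always yield algorithms of the first kind. To prove an $O(n/\log n)$ sample bound, one may assume that each sample arrives with its exact probability, and then spend as many as $n^{0.99}$ samples.

\paragraph{Our results and approaches:}
An $(m,q)$-algorithm sees $m$ samples and $m$ uniformly random elements, all with their probabilities, and makes $q$ adaptive probability queries.
\begin{enumerate}
\item Every $(m,q)$-algorithm for tolerant testing, or for estimating a Lipschitz function, can be replaced by one that draws $O((q+1)n/(\epsilon^2\log(n/m)))$ ordinary samples, at a loss of $\epsilon$ in accuracy (Theorem~\ref{thm:sim}). We cannot generate the view of the original algorithm. Instead we construct a low-variance estimator of its acceptance probability on a random nearby distribution.
\item For a transitive group $G$, the distance to any $G$-invariant property can be estimated to fixed accuracy with $O(n^2/\log|G|)$ samples. If $|G|$ is at most exponential in $n$, some invariant property needs $\Omega(n)$ samples (Theorem~\ref{thm:sym}).
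\item If each element of a poset is comparable with a bounded number of others, the distance to monotonicity can be estimated to any fixed accuracy with $O(n/\log n)$ samples (Theorem~\ref{thm:mon}).
\item Neither the factor $\log(n/m)$ nor the factor $q+1$ in the simulation can be improved (Theorem~\ref{thm:lb}). The proof builds on the bigness construction of \cite{AGPRY19}.
\end{enumerate}
These results concern sample complexity, and the simulation may take exponential time. It also uses tolerance: we make no claim about testers that are only required to accept distributions having the property exactly.

\paragraph{Other related work}
Logarithmic savings are known for symmetric functions \cite{VV17,HJW18} and for additive functions $\sum_i f_i(p(i))$ \cite{JHW18,WY19,HO19}. Our treatment of a single element follows that literature in splitting the sample, localizing, and estimating a smooth approximation without bias. Signed estimators of this kind go back to Good and Toulmin \cite{GT56}; see also \cite{OSW16}.

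Probability queries were combined with samples in \cite{BDKR05} and in the dual access model of Canonne and Rubinfeld \cite{CR14}. Labeled samples are the probability-revealing samples of Onak and Sun \cite{OS18}. Those works use the extra access to avoid lower bounds for ordinary samples. We know of no earlier general transformation in the opposite direction.

Two of our lemmas have close relatives. Lemma~\ref{lem:tensor} is an explicit form of the fact that the ``less noisy'' order on channels tensorizes; see \cite{PW17,MP18}. Lemma~\ref{lem:subset} builds on the conversion of query-based function testers into sample-based ones \cite{GR15,FLV15,DGL21}, from which we take the idea of setting aside frequently queried locations. The relation between symmetry and constant-sample testing of functions is studied in \cite{BY16}.

\section{Preliminaries}

Distributions are over $[n]=\{1,\dots,n\}$, $d_{TV}$ is total variation distance, and logarithms are natural. We write $x_+=\max(x,0)$, and $N$ denotes a standard Gaussian. A \emph{$\rho$-subset} of $[n]$ contains each element independently with probability $\rho$.

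A real function $F$ of distributions is \emph{Lipschitz} if $|F(p)-F(p')|\le d_{TV}(p,p')$. The distance to any property is Lipschitz. An algorithm \emph{estimates $F$ with error $\alpha$} if, for every $p$, its output is within $\alpha$ of $F(p)$ with probability at least $2/3$. An \emph{$\epsilon$-tester} distinguishes, with probability at least $2/3$, distributions that have a property from those that are $\epsilon$-far from it. Constantly many repetitions raise these probabilities to any constant below $1$.

\begin{defn}
An \emph{$(m,q)$-algorithm} receives $m$ independent samples from $p$ and $m$ independent uniform elements of $[n]$. Each received element $i$ is labeled with the exact value $p(i)$. The algorithm may then query $p(i)$ at $q$ adaptively chosen elements. If its output is binary, $\acc(p)$ denotes its acceptance probability.
\end{defn}

We extend such an algorithm arbitrarily to transcripts that are consistent with no distribution.

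\section{Overview of Our Techniques}

\subsection{From queries to samples}

\begin{theorem}\label{thm:sim}
Let $1\le m\le n/2$, $q\ge0$ and $0<\epsilon\le1$, and let $\mathcal A$ be an $(m,q)$-algorithm. Each of the following can be done with $O\left(\frac{(q+1)n}{\epsilon^2\log(n/m)}\right)$ ordinary samples from $p$, where the constant is absolute.
\begin{enumerate}
\item[(a)] If $\mathcal A$ has binary output, and gives the same answer with probability at least $2/3$ on all distributions within distance $\epsilon$ of $p$, output that answer with probability at least $2/3$.
\item[(b)] If $\mathcal A$ estimates a Lipschitz function $F$ with error $\alpha$, estimate $F$ with error $\alpha+\epsilon$.
\end{enumerate}
\end{theorem}

Since an algorithm can ignore labels, we obtain an equivalence.

\begin{corollary}
A sequence of Lipschitz functions can be estimated with every fixed error from $o(n)$ ordinary samples if and only if it can be so estimated by $(o(n),0)$-algorithms.
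\end{corollary}

The proof, in Section~\ref{sec:sim}, uses a parameter $L\approx\log(n/m)/(q+1)$. We define a random perturbation of $p$ with independent coordinates. We cannot draw this perturbation. However, the \emph{law} of each coordinate has an unbiased estimator, a signed measure of size $e^{O(L)}$. Multiplying these measures gives an unbiased estimator for the mean of any statistic of the perturbation, and inflates the variance of a $k$-wise interaction by $e^{O(kL)}$. If the statistic reads only a $\rho$-subset, the same variance is damped by $\rho^k$. For a suitable $\rho=e^{-\Theta(L)}$ the damping wins for every $k$. It then remains to run $\mathcal A$ from a $\rho$-subset, and to make the perturbation sum to exactly one.

\subsection{Properties invariant under a group}

\begin{theorem}\label{thm:sym}
Let $G$ be a transitive group of permutations of $[n]$, with $n\ge2$.
\begin{enumerate}
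\item[(a)] For $0<\epsilon\le1$, every $G$-invariant Lipschitz function can be estimated with error $\epsilon$ from $O\left(\frac{\log(2/\epsilon)}{\epsilon^3}\cdot\frac{n^2}{\log|G|}\right)$ samples.
\item[(b)] If $|G|\le Q^n$ and $n$ is large in terms of $Q$, some $G$-invariant property has no $\frac1{100Q}$-tester with $n$ samples.
\end{enumerate}
Hence, for transitive groups $G_n$, all invariant properties are testable with $o(n)$ samples for every fixed $\epsilon$ if and only if $|G_n|^{1/n}\to\infty$.
\end{theorem}

In Section~\ref{sec:sym} we show that a group of superexponential order contains a nested system of alternating groups, each permuting many small cells. An entropy count finds levels at which the cells have few types. Labeled samples reveal the frequencies of these types, and Theorem~\ref{thm:sim} removes the labels.

\subsection{Distance to monotonicity}

A distribution over a poset is \emph{monotone} if $p(i)\le p(j)$ whenever $i\preceq j$.

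\begin{theorem}\label{thm:mon}
Fix $\Delta$ and $\epsilon>0$. If each element of an $n$-element poset is comparable with at most $\Delta$ others, the distance to monotonicity can be estimated with error $\epsilon$ from $O(n/\log n)$ samples.
\end{theorem}

This order is optimal already for matchings \cite{AGPRY19}. The bounded-degree tester of \cite{AGPRY19} has a better dependence on $\Delta$ and $\epsilon$, but its reduction can lose a factor $2\Delta$ in the distance. Our proof, in Section~\ref{sec:mon}, only has to supply a local algorithm.

\subsection{Lower bounds}

\begin{theorem}\label{thm:lb}
There are constants $\epsilon_0,C>0$ such that, for large $n$:
\begin{enumerate}
\item[(a)] For $C\le m\le n/C$, some Lipschitz function has an $(m,0)$-algorithm with error $\epsilon_0$, while error $2\epsilon_0$ requires $\Omega(n/\log(n/m))$ ordinary samples.
\item[(b)] For $C\le q\le\log n$, some Lipschitz function has a $(1,q)$-algorithm with error $\epsilon_0$, while error $2\epsilon_0$ requires $\Omega(qn/\log n)$ ordinary samples.
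\end{enumerate}
\end{theorem}

Section~\ref{sec:lb} proves this by hiding the bits of a codeword in instances of bigness testing. The factor $\epsilon^{-2}$ is also necessary. The distance to uniformity has an $(O(\epsilon^{-2}),0)$-algorithm \cite{CR14}, and needs $\Omega(n/(\epsilon^2\log n))$ ordinary samples for small fixed $\epsilon$ and large $n$ \cite{JHW18}.

\section{From Queries to Samples}\label{sec:sim}

We derive Theorem~\ref{thm:sim} from three lemmas, which are proved afterwards. The first perturbs one coordinate.

\begin{lemma}\label{lem:one}
Let $L$ be a sufficiently large even integer and $c\ge0$. There are a set $\mathcal Z$ of $L+1$ non-negative numbers, lying with $c$ in an interval of length at most $6\sqrt L$, fully supported distributions $v_\theta$ on $\mathcal Z$, and a function $\kappa$, such that for all $\theta,w\ge0$:
\begin{enumerate}
\item[(i)] $\sum_z\kappa(w,z)=1$ and $\E[\kappa(|\theta+N|,z)]=v_\theta(z)$;
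\item[(ii)] $\sum_z\kappa(w,z)^2/v_\theta(z)\le e^{3L}$;
\item[(iii)] $\E_{Z\sim v_\theta}(Z-\theta)^2\le 300/L+8(c-\theta)^2\,\one[|c-\theta|>\sqrt L]$.
\end{enumerate}
\end{lemma}

The second combines the coordinates.

\begin{lemma}\label{lem:tensor}
Let $W_1,\dots,W_n$ be independent, and let $v_i$ be fully supported distributions on finite sets $\mathcal Z_i$. Suppose that $\E[\kappa_i(W_i,z)]=v_i(z)$ and that, for all $w$,
\[\sum_z\kappa_i(w,z)=1,\qquad \sum_z\kappa_i(w,z)^2/v_i(z)\le B.\]
Let $Z\sim\bigotimes_i v_i$, let $R$ be an independent $\rho$-subset with $\rho B\le1$, and let $T=T(R,Z_R)\in[0,1]$. Then
\[\widehat T=\sum_{z\in\prod_i\mathcal Z_i}\E_R[T(R,z_R)]\prod_i\kappa_i(W_i,z_i)\]
has mean $\E[T]$ and variance at most $\rho B$.
\end{lemma}

Computing $\widehat T$ requires no knowledge of the $v_i$. The third lemma runs an $(m,q)$-algorithm from random subsets.

\begin{lemma}\label{lem:subset}
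Let $\mathcal A$ be an $(m,q)$-algorithm with binary output. Let $a\ge2$, $\tau\ge1/n$ and $\epsilon,\rho\in(0,1]$. Let $S_1,\dots,S_n$ be known lists of at most $a$ non-negative numbers, each a singleton or a subset of $[0,\tau]$ of diameter at most $\epsilon\tau$. Put $t=\lceil10^5(a/\rho)^q\rceil$, and assume
\begin{equation}\label{eq:budget}
(m+q)\,\tau\, t\,a^q\le\rho/1000.
\end{equation}
There is a randomized procedure that reads $u\in\prod_iS_i$ on two independent $\rho$-subsets and outputs a number in $[0,1]$. If $u$ is a distribution, the expected output is within $0.01$ of an average of values $\acc(u')$ with $d_{TV}(u,u')\le\epsilon/2$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:sim}]
Let $L$ be the largest even integer with $8(q+1)L\le\log(n/m)$. If $L$ is below a large absolute constant, we can afford to learn a distribution $\hat p$ within $\epsilon$ of $p$, and we answer according to $\acc(\hat p)$ or $F(\hat p)$. So assume that $L$ is large, and note that $n\ge e^{8L}$. Set
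\[s=\frac{10^8n}{\epsilon^2L},\qquad h=L\sqrt{\frac sn}=\frac{10^4\sqrt L}{\epsilon},\qquad K=\frac{10n}\epsilon,\qquad \rho_0=e^{-5L},\qquad\rho=e^{-6L}.\]
Suppose first that $\mathcal A$ has binary output. Let $a_-$ and $a_+$ be the infimum and supremum of $\acc$ over distributions within $\epsilon$ of $p$. From $O(s)$ samples we compute $\widehat T$ with
\begin{equation}\label{eq:goal}
\Pr\left[a_--0.1\le\widehat T\le a_++0.1\right]\ge1-O(1/L).
\end{equation}

\medskip\noindent\textbf{Step 1: Gaussian observations.}
Let $\theta_i=\sqrt{2sp(i)}$, so that $\|\theta\|_2^2=2s$. Drawing $\Poi(s)$ samples gives independent counts $Y_i\sim\Poi(\theta_i^2/2)$. Let $W_i$ be the square root of a chi-square variable with $2Y_i+1$ degrees of freedom. Its density on $w\ge0$ is
\[\sqrt{2/\pi}\,e^{-(\theta_i^2+w^2)/2}\sum_{y\ge0}\frac{(\theta_iw)^{2y}}{(2y)!},\]
which is the density of $|\theta_i+N|$. Generate an independent copy $W'$ in the same way. Together these use at most $4s$ samples, except with probability $O(1/s)=O(1/L)$.

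\medskip\noindent\textbf{Step 2: the perturbation.}
Call $i$ \emph{heavy} if $W'_i>h$ and \emph{light} otherwise. Call it \emph{exceptional} if it is heavy or $|W'_i-\theta_i|>\sqrt L$. Writing $W'_i=|\theta_i+N_i|$, we have $|W_i'-\theta_i|\le|N_i|$. An exceptional element has $|N_i|>\sqrt L$ or $\theta_i>h/2$, and the latter holds for at most $8s/h^2=8n/L^2$ elements. Thus the left side of
\begin{equation}\label{eq:exc}
\sum_{i\text{ exceptional}}\left(1+(W'_i-\theta_i)^2\right)\le n/L
\end{equation}
has mean $O(n/L^2)$, and \eqref{eq:exc} holds with probability $1-O(1/L)$. Condition on such a $W'$. The number $n'$ of light elements is then at least $n/2$.

For light $i$, apply Lemma~\ref{lem:one} with $c=W'_i$ to obtain $\mathcal Z_i$, $\kappa_i$ and $v_i=v_{\theta_i}$. For heavy $i$, let $\mathcal Z_i=\{W'_i\}$ and $\kappa_i=1$, with $v_i$ the point mass. For the analysis, let $Z\sim\bigotimes v_i$ and
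\[x_i=\lfloor KZ_i^2/(2s)\rfloor.\]
Let $x_i^0$ be the least possible value of $x_i$, which is known. For light $i$ we have $Z_i\le2h$, so
\begin{equation}\label{eq:range}
x_i\le 2KL^2/n,\qquad 0\le x_i-x_i^0\le1+\frac{K\cdot6\sqrt L\cdot4h}{2s}\le L^2.
\end{equation}
By Lemma~\ref{lem:one}(iii) and \eqref{eq:exc}, $\E\|Z-\theta\|_2^2\le308n/L$. Hence with probability at least $0.99$ we have $\|Z-\theta\|_2\le\sqrt{2s}\,\epsilon/30$; call such a $Z$ \emph{good}. For good $Z$, Cauchy--Schwarz gives $\sum_i|Z_i^2/(2s)-p(i)|\le\epsilon/10$. Therefore
\begin{equation}\label{eq:close}
\|(x+b)/K-p\|_1\le\epsilon/5\qquad\text{for every }b\in\{0,1\}^n.
\end{equation}
In particular $\|x+b\|_1\ge K/2$, and the normalization of $x+b$ is within $\epsilon/5$ of $p$ in total variation.

\medskip\noindent\textbf{Step 3: a statistic that reads few coordinates.}
Let $R_0$ be a $\rho_0$-subset and $R_1,R_2$ be $\rho$-subsets, all independent. Define
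\[\widehat\Sigma=\sum_ix_i^0+\frac1{\rho_0}\sum_{i\in R_0}(x_i-x_i^0),\qquad M=\lfloor\widehat\Sigma+n'/2\rfloor.\]
If $M<K/2$, let $T=0$. Otherwise let $b_i$ be independent fair bits for light $i$, and zero for heavy $i$. Let $T$ be the output of the procedure of Lemma~\ref{lem:subset} on $u=(x+b)/M$, using $R_1$ and $R_2$. The list $S_i$ consists of the possible values of $u(i)$, given $M$, as $Z_i$ and $b_i$ vary.

By \eqref{eq:range}, the lists are admissible with $a=2L+2$ and $\tau=5L^2/n$. Condition \eqref{eq:budget} holds because, for large $L$,
\[1000(m+q)\tau ta^q/\rho\le\frac mn\cdot10^9L^2(q+1)a^{2q}e^{6L(q+1)}\le\frac mne^{7L(q+1)}\le1.\]

\medskip\noindent\textbf{Step 4: the mean of the statistic.}
The vector $u$ need not sum to one, so we compare it with a vector that does. Fix a good $Z$ and put $J=M-\sum_ix_i$. By \eqref{eq:range}, $\widehat\Sigma$ has mean $\sum_ix_i$ and variance at most $nL^4/\rho_0$. With probability at least $0.99$ over $R_0$,
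\[|J-n'/2|\le11L^2\sqrt{n/\rho_0}\le n'/2.\]
Fix such an $R_0$. In the \emph{ideal} experiment, $b$ is the indicator of a uniformly random set of $J$ light elements. Then $u$ is a distribution, independent of $R_1,R_2$, and is within $\epsilon/5$ of $p$ by \eqref{eq:close}. By Lemma~\ref{lem:subset}, the ideal mean of $T$ lies in $[a_--0.01,a_++0.01]$.

With probability at least $0.99$, $|R_1\cup R_2|\le200\rho n\le n'/2$. Fix such sets, and reveal the ideal bits of their light elements one at a time. Let $\pi_j$ be the fraction of ones among the light bits still hidden after $j$ steps. It has mean $J/n'$, and by the hypergeometric variance bound, $\Var[\pi_j]\le j/(4(n'-j)^2)\le1/n'$. By the chain rule, the relative entropy of the revealed bits with respect to fair bits is at most
\[\sum_j4\,\E(\pi_j-1/2)^2=O(L^4\rho/\rho_0)=O(L^4e^{-L}).\]
By Pinsker's inequality, the real and ideal bits are within $0.01$ in total variation. Adding the five losses of $0.01$ gives $a_--0.05\le\E[T]\le a_++0.05$.

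\medskip\noindent\textbf{Step 5: estimating the mean.}
The statistic reads $Z$ only on $R=R_0\cup R_1\cup R_2$, a $\rho'$-subset with $\rho'\le e^{-4L}$. Replace $T$ by its conditional mean given $R$ and $Z_R$, which is a known function. Lemma~\ref{lem:tensor}, with $B=e^{3L}$, gives an unbiased estimator $\widehat T$ of $\E[T]$ with variance at most $e^{-L}$. It is computed from $W$ and $W'$ alone. Chebyshev's inequality proves \eqref{eq:goal}, and comparing $\widehat T$ with $1/2$ proves (a).

\medskip
For (b), let $\hat p$ be the empirical distribution of $\lceil s\rceil$ separate samples. As $\E\,d_{TV}(p,\hat p)\le\sqrt{n/s}$, we have $|F(\hat p)-F(p)|\le\epsilon\sqrt L$ with probability at least $0.99$. For integers $|j|\le\lceil\sqrt L\rceil$, let $y_j=F(\hat p)+j\epsilon$, and apply \eqref{eq:goal} to the algorithm that accepts when $\mathcal A$ outputs at most $y_j$. We use the same samples for all $j$, and the total failure probability is $O(L^{-1/2})$. Barring failure, every $y_j\ge F(p)+\alpha+\epsilon$ is accepted and every $y_j<F(p)-\alpha-\epsilon$ is rejected. Output the least accepted $y_j$, or the largest $y_j$ if none is accepted. The error is at most $\alpha+2\epsilon$, and rescaling $\epsilon$ finishes the proof.
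\end{proof}

\subsection{Proof of Lemma~\ref{lem:one}}

We first choose $b\in[2\sqrt L,6\sqrt L]$ and an integer $j\ge0$ such that $I=[jb,(j+1)b]$ contains every $\theta\ge0$ with $|\theta-c|\le\sqrt L$. If $c\le\sqrt L$, take $I=[0,2\sqrt L]$. Otherwise let $2j+1$ be the largest odd integer at most $c/\sqrt L$, and take $b=2c/(2j+1)$, so that $c$ is the midpoint of $I$.

Let $\psi:\mathbb R\to I$ be the even, $2b$-periodic map that is the identity on $I$. It is $1$-Lipschitz. Let $\Gamma$ be the set of $2L$ multiples of $b/L$ modulo $2b$, and put $\mathcal Z=\psi(\Gamma)$. We use the Jackson kernel
\[J(t)=\frac{|P(e^{\mathrm i\pi t/b})|^2}{2L\sigma},\quad\text{where}\quad P(\zeta)=\sum_{l=0}^L\min(l,L-l)\zeta^l,\quad\sigma=\sum_{l=0}^L\min(l,L-l)^2\ge\frac{L^3}{12}.\]
It is an even, non-negative trigonometric polynomial of degree less than $L$ with constant term $1/(2L)$. Each of its coefficients therefore has modulus at most $1/(2L)$.

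Summing a trigonometric polynomial of degree less than $2L$ over a translate of $\Gamma$ gives $2L$ times its constant term. The polynomial $(1-\zeta)P(\zeta)$ has $L$ non-zero coefficients, all $\pm1$. Hence
\[\sum_{g\in\Gamma}J(\theta-g)=1,\qquad\sum_{g\in\Gamma}J(\theta-g)\,|1-e^{\mathrm i\pi(\theta-g)/b}|^2=\frac L\sigma\le\frac{12}{L^2}.\]
Draw $g\in\Gamma$ with probability $(1-L^{-2})J(\theta-g)+1/(2L^3)$, and let $v_\theta$ be the law of $Z=\psi(g)$.

Let $\|t\|$ be the distance from $t$ to $2b\mathbb Z$. Since $|1-e^{\mathrm i\pi t/b}|\ge2\|t\|/b$,
\[\E(Z-\psi(\theta))^2\le\E\|g-\theta\|^2\le3b^2/L^2+b^2/L^2\le144/L.\]
Also $\psi(\theta)=\theta$ if $|\theta-c|\le\sqrt L$, and $|\psi(\theta)-\theta|\le2|\theta-c|$ always, because $\psi(c)=c$. This proves (iii).

Each fiber of $\psi$ in $\Gamma$ has the form $\{g,-g\}$. Thus $v_\theta(z)$, defined by the same formula for all real $\theta$, is even in $\theta$, and
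\[v_\theta(z)=\sum_{l=0}^{L-1}\beta_l(z)\cos(\omega_l\theta),\qquad\omega_l=\frac{\pi l}b\le\frac{\pi\sqrt L}2,\qquad\sum_l|\beta_l(z)|\le2.\]
Define $\kappa(w,z)=\sum_l\beta_l(z)e^{\omega_l^2/2}\cos(\omega_lw)$. Since $\sum_zv_\theta(z)=1$ identically, $\sum_z\beta_l(z)=\one[l=0]$. Together with $\E\cos(\omega|\theta+N|)=e^{-\omega^2/2}\cos(\omega\theta)$, this gives (i). Finally, $|\kappa|\le2e^{\pi^2L/8}$ and $v_\theta(z)\ge1/(2L^3)$. The sum in (ii) is therefore at most $8(L+1)L^3e^{\pi^2L/4}\le e^{3L}$. \qed

\subsection{Proof of Lemma~\ref{lem:tensor}}

Let $f(z)=\E_R[T(R,z_R)]$. Choose an orthonormal basis of each $L^2(v_i)$ that contains the constant $1$, and let $\chi$ range over the product basis. Let $A(\chi)$ be the set of coordinates where $\chi$ has a non-constant factor. Put $f_A=\sum_{A(\chi)=A}\langle f,\chi\rangle\chi$.

If $A(\chi)\not\subseteq R$, averaging over an unread coordinate makes $T\chi$ vanish. Thus
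\[\langle f,\chi\rangle=\E\big[T\,\chi(Z)\,\one[A(\chi)\subseteq R]\big].\]
The functions $\rho^{-|A(\chi)|/2}\chi(Z)\one[A(\chi)\subseteq R]$ are orthonormal, so Bessel's inequality gives
\[\sum_A\rho^{-|A|}\|f_A\|_2^2\le\E[T^2]\le1.\]
Consider the linear map $\mathcal K_i\phi=\sum_z\kappa_i(W_i,z)\phi(z)$ from $L^2(v_i)$ to square-integrable functions of $W_i$. It preserves constants and means. By Cauchy--Schwarz its norm is at most $\sqrt B$. We have $\widehat T=\mathcal Kf$ for $\mathcal K=\bigotimes_i\mathcal K_i$.

The variable $\mathcal Kf_A$ depends only on $(W_i)_{i\in A}$ and has mean zero in each of them. So these variables are orthogonal, and $\E[\widehat T]=f_\emptyset=\E[T]$. Norms of operators between Hilbert spaces multiply under tensor products, whence
\[\Var[\widehat T]\le\sum_{A\ne\emptyset}B^{|A|}\|f_A\|_2^2\le\rho B\sum_{A\ne\emptyset}\rho^{-|A|}\|f_A\|_2^2\le\rho B.\]
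This proves the lemma. \qed

\subsection{Proof of Lemma~\ref{lem:subset}}

Call $i$ \emph{unknown} if $|S_i|>1$. A \emph{seed} consists of the coins of $\mathcal A$ and its $2m$ labeled elements. The procedure below is defined for all $u\in\prod_i S_i$, and we analyze it when $u$ is a distribution. Let $R_1,R_2$ be the two subsets.

\medskip\noindent\textbf{Generating seeds.}
For every $i$, draw $\Poi(4tm\max S_i)$ candidate copies and $\Poi(4tm/n)$ uniform copies. Keep each candidate with probability $u(i)/\max S_i$. In random order, the kept candidates are $\Poi(4tm)$ samples from $u$, and the uniform copies are $\Poi(4tm)$ uniform elements.

We need to read an unknown $u(i)$ only if some copy of $i$ is drawn. These events are independent, and have known probabilities at most $8tm\tau\le\rho$. So we can generate them by thinning $R_1$, and then draw the counts from their conditional laws. Except with probability $2\cdot10^{-5}$, in which case we output $0$, we obtain enough elements for $2t$ seeds. Up to this error, we may treat them as independent seeds $\omega_1,\dots,\omega_{2t}$.

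\medskip\noindent\textbf{Removing popular queries.}
Let $U(\omega)$ be the set of unknown elements that $\mathcal A$ can query on seed $\omega$, over all answers from the lists. Then $|U(\omega)|\le a^q$. Put $D=U(\omega_1)\cup\dots\cup U(\omega_t)$. In a \emph{modified run}, a query to $i\in D$ is answered by $\min S_i$, and other queries are answered by $u$. Let $\pi$ be the probability, given $D$, that a modified run with a fresh seed accepts.

Obtain $u'$ by lowering $u(i)$ to $\min S_i$ for $i\in D$, and placing the removed mass on a uniformly random element $i^*$. This moves at most $ta^q\epsilon\tau\le\epsilon/2$ mass. A run on $u'$ can be coupled to coincide with a modified run, unless the seed contains an element of $D$ or the modified run encounters $i^*$. Hence
\[|\pi-\E_{i^*}\acc(u')|\le2m\tau ta^q+(2m+q)/n\le0.004.\]

\medskip\noindent\textbf{Estimating $\pi$.}
For $t<j\le2t$, let $Q_j$ be the set of unknown elements outside $D$ queried in the modified run on $\omega_j$. Define
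\[X_j=\rho^{-|Q_j|}\,\one[Q_j\subseteq R_2]\,\one[\text{the run accepts}].\]
We compute $X_j$ by abandoning the run as soon as it needs a value outside $R_2$. We have $\E[X_j\mid D]=\pi$ and $\E[X_j^2]\le\rho^{-q}$. For $j\ne l$,
\[\E[X_jX_l\mid D]\le\pi^2+\rho^{-q}\Pr[Q_j\cap Q_l\ne\emptyset\mid D].\]
With $\gamma_i=\Pr[i\in U(\omega)]$,
\[\Pr[Q_j\cap Q_l\ne\emptyset]\le\sum_i\gamma_i^2(1-\gamma_i)^t\le\frac1t\sum_i\gamma_i\le\frac{a^q}t.\]
So the average $\bar X$ of the $X_j$ satisfies $\E(\bar X-\pi)^2\le2(a/\rho)^q/t\le2\cdot10^{-5}$. We output $\min(\bar X,1)$, whose expected distance from $\pi$ is below $0.005$. The three errors sum to less than $0.01$. \qed

\section{Properties Invariant Under a Group}\label{sec:sym}

Write $\Lambda=(\log|G|)/n$, so $\Lambda\le\log n$. The following lemma learns a vector up to $G$ from a random subset of its entries.

\begin{lemma}\label{lem:learn}
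Let $G$ be transitive with $\Lambda$ sufficiently large. Let $y\in\mathbb Z^n$ be known, and let $x$ be an unknown member of a known finite set $\mathcal X\subseteq\mathbb Z^n$. Suppose that the $G$-orbit of $(x,y)$ has size at most $e^{En}$, where $E\ge1$. From the values of $x$ on an $e^{-\Lambda/64}$-subset, one can compute $x'\in\mathcal X$ with
\[\E\left[\min_{g\in G:\,gy=y}\frac{|\{i:(gx)_i\ne x'_i\}|}n\right]=O(E/\Lambda).\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
(a) Let $\lambda=c\,\epsilon\Lambda/\log(2/\epsilon)$ for a small constant $c$. It suffices to achieve error $O(\epsilon)$ with $O(n/(\lambda\epsilon^2))$ samples. If $\lambda\le1$ we learn $p$, so assume $\lambda>1$, which makes $\Lambda$ large. Extend $F$ to all vectors by $F(w)=\min_{p'}\left(F(p')+\|w-p'\|_1/2\right)$. The extension is $G$-invariant and $\frac12$-Lipschitz in $\ell_1$.

Let $\tau=\lambda/n$, and let $\hat p$ be the empirical distribution of $s_1=\lceil1/(\tau\epsilon^2)\rceil$ samples. Put $U=\{i:\hat p(i)>\tau\}$. For a distribution $p'$, let $w(p')$ equal $\hat p$ on $U$ and $\min(p',\tau)$ elsewhere. Always $|w(p)_i-p(i)|\le|\hat p(i)-p(i)|$. If $p(i)>\tau/2$, this has mean at most $\sqrt{p(i)/s_1}\le2\epsilon p(i)$. Otherwise the error is at most $2(\hat p(i)-p(i))^2/\tau$, which has mean at most $2\epsilon^2p(i)$. Hence $\E\|w(p)-p\|_1\le2\epsilon$. It remains, with $\hat p$ fixed, to estimate the Lipschitz function $p'\mapsto F(w(p'))$.

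Let $K=n/\epsilon$. Write $\lfloor Kw(p')\rfloor=x+y$, where $y$ is supported on $U$ and $x$ on its complement. Then $y$ is known, $x\in\mathcal X=\{0,\dots,\lfloor K\tau\rfloor\}^n$, and $\|(x+y)/K-w(p')\|_1\le\epsilon$. Each of $x$ and $y$ has sum at most $K$, and there are at most $(e(1+1/\epsilon))^n$ such vectors. So Lemma~\ref{lem:learn} applies with $E=O(\log(2/\epsilon))$. A wrong entry of $x/K$ costs at most $\tau$, so $F((x'+y)/K)$ has expected error $O(\epsilon+\lambda E/\Lambda)=O(\epsilon)$.

A Poisson number of uniform elements forms the required random subset. We thus have an $(m,0)$-algorithm with $m=O(ne^{-\Lambda/64})$, so that $\log(n/m)=\Omega(\Lambda)$. Theorem~\ref{thm:sim}(b) converts it into one using $O(n/(\epsilon^2\Lambda))$ ordinary samples.

(b) Choose $8^n$ independent uniform points of the simplex. A histogram of $n$ samples takes at most $4^n$ values. Compare its law when $p$ is a random chosen point with its law $\nu$ when $p$ is uniform on the simplex. The probability of a histogram $z$ under the first law has mean $\nu(z)$ and variance at most $\nu(z)/8^n$. By Cauchy--Schwarz, some choice of points makes the two laws $2^{-n/2}$-close.

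Let the property consist of all $G$-images of these points, and let $\epsilon=1/(100Q)$. Projecting onto $n-1$ coordinates shows that an $\epsilon$-ball occupies at most a $(4\epsilon)^{n-1}$ fraction of the simplex. So a uniform point is within $\epsilon$ of the property with probability at most $(8Q)^n(4\epsilon)^{n-1}=8Q\cdot0.32^{n-1}$. For large $n$, a tester would distinguish the two laws, which is impossible.
\end{proof}

\subsection{The structure of large transitive groups}

A \emph{hierarchy} has levels $1,\dots,J$. Level $j$ partitions $[n]$ into \emph{cells} of size $k_j$, grouped into \emph{families} of $r_j$ cells. Each family of level $j$ lies inside a cell of level $j+1$, where $[n]$ counts as the one cell of level $J+1$.

A \emph{hierarchy group} $H=H_{[n]}$ is built as follows. A cell $B$ of level $1$ has trivial group $H_B$. A higher cell has the direct product of the groups of its families from the level below. The cells of a family $A$ are identified with each other in a way that identifies their groups. An element of $H_A$ acts on each cell by an arbitrary member of that cell's group, and then permutes the cells by an arbitrary even permutation.

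\begin{lemma}\label{lem:structure}
If $G$ is transitive and $\Lambda$ is sufficiently large, then $G$ contains a hierarchy group for which $c_j=(\log r_j)/k_j$ satisfies
\[r_j\ge e^{\Lambda/10},\qquad c_j\ge1/\log r_j,\qquad\sum_jc_j\ge\Lambda/2.\]
\end{lemma}

\begin{proof}
We use two classical facts. A primitive group of degree $r$ that does not contain the alternating group $\mathrm{Alt}_r$ has order at most $4^r$ \cite{PS80}. Next, if a subgroup of a direct power of a finite non-abelian simple group projects onto every factor, then the factors split into sets, called strips, such that the subgroup is a direct product of one full diagonal subgroup per strip \cite{Sco80}.

\medskip\noindent\textbf{Finding the levels.}
Take a maximal chain of $G$-invariant partitions from $\{[n]\}$ to the singletons. At one step, each \emph{parent} splits into $r$ \emph{children} of size $b$, and the stabilizer of a parent acts primitively on its children. Let $P$ be the group induced on all children by the elements that fix every parent. The product of $|P|$ over the steps is $|G|$. We call $(\log|P|)/n$ the contribution of the step.

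Discard the step if $P$ is trivial, if the primitive action does not contain $\mathrm{Alt}_r$, or if $r<e^{\Lambda/10}$. Such a step contributes at most $(\log4+\Lambda/10)/b$.

Otherwise $P$ induces a non-trivial normal subgroup of the primitive group in every parent, and this subgroup contains $\mathrm{Alt}_r$. Let $P_0\le P$ consist of the elements that are even in every parent. It contains $[P,P]$, so it projects onto each $\mathrm{Alt}_r$, and is a product of diagonals. Automorphisms of $\mathrm{Alt}_r$ are induced by permutations when $r\ge7$. The children in a strip therefore fall into $r$ classes according to their stabilizers in $P_0$, and the diagonal permutes the classes as $\mathrm{Alt}_r$. Call the union of a class a cell, and the union of a strip a family.

As $G$ normalizes $P_0$, both partitions are $G$-invariant. All cells thus have the same size $k\ge b$. The step contributes at most $(\log r)/k+1/b$. Discard it also if $k>\log^2r$, in which case $(\log r)/k\le b^{-1/2}$. The values of $b$ at least double along the chain. Hence the retained steps satisfy
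\[\sum(\log r)/k\ge\Lambda-\Lambda/5-O(1)\ge\Lambda/2.\]

\medskip\noindent\textbf{Moving three cells.}
Suppose the supports of $g$ and $g'$ intersect exactly in a set $B$, and each moves $B$ off itself. Direct calculation shows that their commutator is a product of $3$-cycles on the triples $\{i,gi,g'i\}$ for $i\in B$.

In a retained step, choose a prime $\ell$ with $k+1<\ell\le2k+2$. Lift an $\ell$-cycle on the cells of one family from $P_0$ to $G$, and raise the lift to the power $k!$. The result moves these $\ell$ cells and fixes all other points. Apply the commutator fact to two such elements that share one cell, and then conjugate. We find that any three cells of a family are cycled by an element of $G$ of order $3$ that fixes all other points.

We claim that the cells of a family can be identified so that $G$ realizes all even permutations \emph{rigidly}, that is, respecting the identifications and fixing all points outside the family. Two of the above elements that share one cell define such identifications on five cells. Suppose we have them on $B_0,\dots,B_{t-1}$, with $t\ge5$. Take $g$ cycling $B_0,B_t,B_1$, and identify $B_0$ with $B_t$ by $g$. Its commutator with the rigid cycle on $B_0,B_2,B_3$ is a rigid cycle on $B_0,B_t,B_2$. This extends the claim to $t+1$ cells.

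\medskip\noindent\textbf{Nesting.}
Consider retained steps with parameters $(k,r)$ and $(k',r')$, the second being closer to the singletons. Then $k\ge r'$, so $r\ge e^{\sqrt{r'}}\ge k'r'+3$. Suppose a family $A'$ of the second step meets a cell $B$ of the first and also has a point outside $B$. Cycle $B$ with two cells of its family that avoid $A'$. This fixes a point of $A'$ and moves another out of $A'$, contradicting invariance. So the retained steps form a hierarchy.

Finally, construct $H$ recursively from the top. In each family choose a rigid alternating group, construct the group of one cell, and conjugate it to the other cells.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:learn}}

Let $H$ be given by Lemma~\ref{lem:structure}, and write $u=(x,y)$. The \emph{type} of a cell $B$ is the $H_B$-orbit of $u|_B$, and its \emph{$y$-type} is the orbit of $y|_B$. For a family $A$, let $\mu_A$ be the distribution of the type of a uniformly random cell of $A$, and let $\mathsf H(\mu_A)$ be its entropy. Let $e_j$ be the average of $\mathsf H(\mu_A)/\log r_j$ over the families of level $j$.

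\medskip\noindent\textbf{Most levels have few types.}
The types in a family of $r$ cells have at least $e^{r(\mathsf H(\mu_A)-1)}$ distinct rearrangements, because $(t/e)^t\le t!\le t^t$. At least half of them arise from even permutations. The $H_A$-orbit of $u|_A$ therefore has size at least $e^{r(\mathsf H(\mu_A)-2)}$ times the product of the orbit sizes of the cells. By induction on the level,
\begin{equation}\label{eq:entropy}
\sum_jc_je_j\le E+\sum_j2/k_j\le E+4.
\end{equation}

\medskip\noindent\textbf{A sample of cells represents a family.}
For a cell or family $X$, let $d_X((x,y),(x',y'))$ be the least fraction of points of $X$ on which $hx$ and $x'$ differ, over $h\in H_X$ with $hy=y'$ on $X$. Let it be $1$ if there is no such $h$. This is a metric on $H_X$-orbits.

For a non-empty set $I$ of cells of $A$, let $\delta_A(u)$ be $1/r$ plus the total variation distance between $\mu_A$ and the distribution of types in $I$. We claim that if $u$ and $u'$ have the same $y$, then
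\begin{equation}\label{eq:family}
d_A(u,u')\le\delta_A(u)+\delta_A(u')+\avg_{B\in I}d_B(u,u').
\end{equation}
By the triangle inequality, the right side minus $2/r$ bounds the transportation cost between the type distributions of $u$ and $u'$. By Birkhoff's theorem, a permutation of the cells attains that cost. Pairs with different $y$-types cost $1$. Since the multisets of $y$-types agree, we can rematch those pairs within $y$-types at no greater cost. If the resulting permutation is odd, it is not the identity, so two cells share a $y$-type. Exchanging their partners fixes the parity and costs at most $2/r$. This proves \eqref{eq:family}.

Now let $I$ be a uniformly random set of $\lceil\sqrt r\rceil$ cells. Types of probability below $r^{-1/4}$ have total mass at most $4\mathsf H(\mu_A)/\log r$, and there are at most $r^{1/4}$ other types. Therefore
\begin{equation}\label{eq:delta}
\E[\delta_A(u)]\le4\mathsf H(\mu_A)/\log r+2r^{-1/8}.
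\end{equation}

\medskip\noindent\textbf{Choosing the levels.}
Let $R$ be the given $\rho$-subset, where $\rho=e^{-\Lambda/64}$, and let $C=\sum_jc_j\ge\Lambda/2$. We choose a level $j$, and a set $V_B\subseteq B$ for each of its cells, such that $\rho^{|V_B|}\ge r_j^{-1/4}$.

\emph{Case 1: some $c_j\ge C/8$.} Take this $j$ and $V_B=B$. Then $\rho^{k_j}\ge e^{-c_jk_j/4}=r_j^{-1/4}$, and $e_j=O(E/\Lambda)$ by \eqref{eq:entropy}.

\emph{Case 2: all $c_j<C/8$.} Classify the levels by the interval $(2^{-t-1}C/8,\,2^{-t}C/8]$ that contains $c_j$. Pair each level $j$ with the next lower level $j'$ of its class, if there is one. The levels without such a $j'$ have total weight at most $C/4$. Choose $j$ among the others with probability proportional to $c_j$. The map $j\mapsto j'$ is injective and $c_j\le2c_{j'}$, so \eqref{eq:entropy} gives $\E[e_j+e_{j'}]=O(E/\Lambda)$.

In every family $A'$ of level $j'$, choose a uniformly random set $I_{A'}$ of $\lceil\sqrt{r_{j'}}\rceil$ cells. Let $V_B$ be the union of the chosen cells inside $B$, so $|V_B|\le2k_j/\sqrt{r_{j'}}$. We have $c_j\ge c_{j'}/2\ge1/(2\log r_{j'})$ and $r_{j'}\ge e^{\Lambda/10}$. For large $\Lambda$ this gives $|V_B|\Lambda/64\le c_jk_j/4$, as required.

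\medskip\noindent\textbf{The learner.}
In each family $A$ of level $j$, choose a uniformly random set $I_A$ of $\lceil\sqrt{r_j}\rceil$ cells among those with $V_B\subseteq R$. Say that $A$ \emph{fails} if there are too few. Cells qualify independently, with a common probability of at least $r_j^{-1/4}$. So $A$ fails with probability $O(r_j^{-3/4})$. Given that it does not fail, $I_A$ is uniform and independent of the sets $I_{A'}$.

For any $u'=(x',y)$, let $\mathrm{err}(u')$ be the average over the families $A$ of level $j$ of
\[\delta_A(u')+\avg_{B\in I_A}\ \avg_{A'\subseteq B}\delta_{A'}(u').\]
Here each $\delta$ refers to the chosen set of cells, the second term is omitted in Case 1, and a failed family contributes $1$. If $u'$ agrees with $u$ on $R$, then \eqref{eq:family}, applied at level $j$ and in Case 2 also at level $j'$, gives
\[d_{[n]}(u,u')\le\mathrm{err}(u)+\mathrm{err}(u').\]
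This uses the fact that the group of a cell contains the product of the groups of its families at any one lower level.

Output the $x'\in\mathcal X$ that minimizes $\mathrm{err}$ among those agreeing with $x$ on $R$. Then $d_{[n]}(u,u')\le2\,\mathrm{err}(u)$. By \eqref{eq:delta}, $\E[\mathrm{err}(u)]=O(E/\Lambda+e^{-\Lambda/80})=O(E/\Lambda)$. \qed

\section{Estimating the Distance to Monotonicity}\label{sec:mon}

\begin{proof}[Proof of Theorem~\ref{thm:mon}]
By Theorem~\ref{thm:sim}, it suffices to give an $(O(1),O(1))$-algorithm with error $O(\epsilon)$. As in \cite{AGPRY19}, we use duality to pass to matchings of violated pairs. Here we need an exact formula.

The distance is the minimum of $\sum_i(p(i)-u(i))_+$ over monotone $u\ge0$ with $\sum_iu(i)\le1$, since adding a constant completes such a $u$ to a distribution. By LP duality it equals $\max_{0\le t\le1}\Phi_t$, where
\[\Phi_t=\min_{u\ge0\text{ monotone}}\ \sum_i\left[(1-t)(p(i)-u(i))_++t(u(i)-p(i))_+\right].\]
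Multipliers $t>1$ give negative values, as $u=0$ shows. The function $\Phi_t$ is concave with values in $[0,1]$. For $k=\lceil2/\epsilon\rceil$, restricting $t$ to $\{1/k,\dots,(k-1)/k\}$ therefore loses at most $\epsilon$.

Let $S_y=\{i:p(i)>y\}$. Decomposing $p$ and $u$ into level sets gives
\[\Phi_t=\int_0^\infty\min_{U\text{ upward closed}}\left[(1-t)|S_y\setminus U|+t|U\setminus S_y|\right]dy.\]
Equality holds because the smallest minimizers are nested. Indeed, if $U,U'$ are optimal for $S\subseteq S'$, then replacing them by $U\cap U'$ and $U\cup U'$ does not increase the total cost.

The integrand is the minimum weight of a vertex cover of the pairs $i\preceq j$ with $i\in S_y$ and $j\notin S_y$, where the weights are $1-t$ on $S_y$ and $t$ elsewhere. Replace each element by $k(1-t)$ or $kt$ copies accordingly. By K\H{o}nig's theorem, the integrand is $1/k$ times the maximum matching size in the resulting graph. This graph is a subgraph of a known graph on $[n]\times[k]$ of degree at most $k\Delta$.

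We approximate the matching locally, in the manner of \cite{NO08}. Color the paths of length less than $2k$ in the known graph with $O(1)$ colors, so that intersecting paths have different colors. For each odd length in increasing order, and each color in turn, augment along all augmenting paths of that length and color. By \cite{HK73}, no augmenting path shorter than $2k$ remains, so the matching has at least $1-1/k$ times the maximum size. There are $O(1)$ rounds. Hence $O(1)$ queries near $i$ determine how many copies of $i$ are matched.

Draw $i\sim p$ and $y$ uniformly from $[0,p(i))$. The pair $(i,y)$ has density $1$ on $\{i\in S_y\}$, and each matched edge has exactly one end over $S_y$. So the number of matched copies of $i$, divided by $k$, lies in $[0,1]$ and has mean within $\epsilon$ of $\Phi_t$. Averaging $O(k^2\log k)$ trials for each $t$, and taking the maximum, gives the estimate.
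\end{proof}

\section{Lower Bounds for the Simulation}\label{sec:lb}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
We use the bigness priors of \cite[Section 4]{AGPRY19}, with parameters $\nu=1/2$ and $\lambda=3L^2/2$. For an absolute constant $c_0>0$ and every integer $L\ge2$, they are random variables $V_0,V_1\in[0,L^2]$ with mean $1$ and equal first $L$ moments, such that $V_0\ge c_0$ and $\gamma=\Pr[V_1=0]\ge c_0$. Two Poisson mixtures whose mixing laws lie in $[0,M]$ and share $L$ moments are within $(eM/2L)^L$ in total variation \cite{WY19}. For $s=n/(4L)$, the laws of $\Poi(sV_0/n)$ and $\Poi(sV_1/n)$ are thus within $e^{-L}$.

Split the domain into blocks of size $g$, and the blocks into groups of $k$. Here $g$ and $k$ exceed a large constant, and $k$ is even. We may assume that $gk$ divides $n$, by leaving at most half of the domain unused. The binary entropy of $1/10$ is below $1/2$ bit. So the Gilbert--Varshamov bound gives a linear code $\mathcal C\subseteq\{0,1\}^k$ of dimension $k/2$ and dual distance greater than $k/10$. For the same reason, a uniform word is at distance at least $k/10$ from $\mathcal C$ with probability $1-2^{-\Omega(k)}$. Define
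\[D_B(p)=\sum_{i\in B}\left(\frac{c_0}n-p(i)\right)_+,\qquad F(p)=\frac12\sum_{\text{groups}}\ \min_{\sigma\in\mathcal C}\ \sum_{B\text{ in the group}}\left|D_B(p)-\frac{c_0\gamma g}n\sigma_B\right|.\]
The function $F$ is Lipschitz.

Give each group an independent word $\sigma$, uniform in $\mathcal C$ in the first experiment and uniform in $\{0,1\}^k$ in the second. Give the elements of block $B$ independent weights distributed as $V_{\sigma_B}/n$, and normalize to obtain $p$. Then
\[\E\sum_B\left|D_B(p)-c_0\gamma g\sigma_B/n\right|\le1/\sqrt g+L/\sqrt n.\]
We will have $L=O(\log n)$. So with probability at least $0.98$, $F\le0.001c_0^2$ in the first experiment and $F\ge0.024c_0^2$ in the second. With $\epsilon_0=c_0^2/200$, error $2\epsilon_0$ distinguishes these cases.

Draw Poisson counts with means $s$ times the weights. With probability $1-o(1)$ they contain at least $s/2$ samples from $p$. Put $\eta=ge^{-L}$. The counts of a block can be generated by consulting its bit with probability $\eta$, and otherwise using a law that does not depend on the bit. Any $k/10$ bits of a random codeword are uniform. Hence the two experiments are within $\frac n{gk}2^k\eta^{k/10}$ in total variation. This is at most $0.01$ for
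\[L=\left\lceil\log g+\frac{10}k\log\frac{100n}{gk}\right\rceil+7,\]
so $\Omega(n/L)$ samples are necessary.

For (a), use one group, with $k$ a small constant multiple of $m$. The $m$ labeled uniform elements give unbiased estimates of all the $D_B$, each with variance $O(1/(mk))$. The total expected error is $O(\sqrt{k/m})\le\epsilon_0/3$, and $L=O(\log(n/m))$.

For (b), let $g$ be constant and $k$ a small constant multiple of $q$. Each group contributes at most $gk/n$ to $F$. Querying all elements of $O(\epsilon_0^{-2})$ random groups therefore estimates $F$ with error $\epsilon_0$. Here $L=O((\log n)/q)$.
\end{proof}

\end{document}
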